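\documentclass[a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\tp}{\otimes}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\inv}{^{-1}}
\newcommand{\sh}[1]{\langle #1\rangle}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rad}{rad}
\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\title{The Clebsch--Gordan problem for the dihedral group of order eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We decompose the tensor product of any two finite-dimensional modules of the dihedral
group of order $8$ over an algebraically closed field of characteristic $2$. The answer
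is a recursion on the words and eigenvalues that classify the indecomposable modules.
As a consequence, we determine the algebraic modules of this group, and show that
Craven's conjecture on algebraic modules of dihedral $2$-groups fails in both directions.
\end{abstract}

\maketitle

\section{Introduction}

The Clebsch--Gordan problem for a finite group asks for the indecomposable summands of
the tensor product of two indecomposable modules, that is, for the multiplication table
of the Green ring. Among $p$-groups in characteristic $p$ it has been solved for the
cyclic groups, in recursive form \cite{Gr,Re}, and for the Klein four-group
\cite{Ba,Co}. To our knowledge, it has not been solved for any non-abelian $p$-group.

The natural candidates are the dihedral $2$-groups, whose indecomposable modules Ringel
\cite{Ri} listed in 1975. Bessenrodt \cite{Be} found the endotrivial ones, and Archer
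\cite{Ar} showed that the odd-dimensional ones form a torsion-free group modulo
even-dimensional summands. Darp\"o and Gill \cite{DG} computed the Loewy length of every
tensor product, and decided when it has a projective summand. Craven \cite{Cr} studied
\emph{algebraic} modules, those whose tensor powers involve only finitely many
indecomposables. He conjectured that a faithful indecomposable module which is not
induced from a proper subgroup is algebraic if and only if it is periodic.

Here we solve the Clebsch--Gordan problem for $D_8$. We first solve it for the group
algebras of all dihedral $2$-groups equipped with a different, additive, coproduct; this
generality is needed, because the recursion for $D_8$ passes through all these algebras.
We then show that for $D_8$ the two coproducts give isomorphic products, with explicit
exceptions. That comparison uses that $D_8$ is abelian modulo its centre. For the group
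coproduct in order $16$ and above, the problem remains open.

Let $k$ be algebraically closed of characteristic $2$, and let
$\Lambda_0=k\langle X,Y\rangle/(X^2,Y^2)$. The element $Z=XY+YX$ is central. For a power
of two $q\ge1$, the algebra $\Lambda_q=\Lambda_0/(Z^q)$ is the group algebra of the
dihedral group of order $4q$ generated by $\sigma=1+X$ and $\tau=1+Y$. For $\kappa\in k$,
let $X$ act on $M\tp_\kappa N$ as
\[X\tp1+1\tp X+\kappa\,X\tp X,\]
and $Y$ likewise. Thus $\tp_1$ is the tensor product of group representations. We write
$\tp$ for the \emph{additive} product $\tp_0$. Modules over these algebras are
finite-dimensional, $\Omega$ is the Heller shift, and $H(E,d)=\ker d/\im d$ when $d^2=0$.

A word $w=a_1\cdots a_r$ alternating between $X^{\pm1}$ and $Y^{\pm1}$ defines a
\emph{string} $M(w)$ with basis $e_0,\dots,e_r$. If $a_i$ is a direct letter, it sends
$e_i$ to $e_{i-1}$; otherwise $a_i\inv$ sends $e_{i-1}$ to $e_i$. An end not adjacent to
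a letter $X^{\pm1}$ is an \emph{$X$-end}; these form a basis of $H(M(w),X)$. A primitive
cyclic word defines \emph{bands} $M(w,\lambda,n)$, in which each $e_i$ stands for $k^n$
and the composite $a_1\cdots a_r$ is a Jordan block with eigenvalue $\lambda\ne0$. We allow
$w=XY$, the only case in which $Z$ is not nilpotent. The module $\Lambda_0/(Z^r)$ is the
band $M((XY)^r(YX)^{-r},1,1)$.

In a reduced word in two letters, a \emph{leg} is a maximal subword whose letters
alternate and have the same sign. The endpoints of legs are \emph{joints}; the empty
word has one joint. A direct leg has its \emph{bottom} on the left and its \emph{top} on
the right, and an inverse leg the opposite. The joints of a string or band are
alternately \emph{valleys} (bottoms) and \emph{peaks} (tops).

We use two groups of known results. The first is the classification of representations
of bunches of chains \cite{Bo,CB2}, which contains Ringel's theorem.

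\begin{thm}\label{flags}
Consider systems of finitely many vector spaces, each with two flags, together with
isomorphisms between prescribed disjoint pairs of distinct factors of these flags. A
basis compatible with these data is the vertex set of a graph of valency at most two.
The indecomposable systems are those given by paths, and by cycles without symmetry
carrying an invertible Jordan block as monodromy. They are pairwise non-isomorphic,
except that reversing a cycle inverts its monodromy.
\end{thm}

\begin{thm}\label{known}
\begin{enumerate}
\item \cite{CB1,Kr} Let $W,W'$ be strings or bands on which $Z$ is nilpotent, with block
sizes $n,n'$ (equal to $1$ for strings). Then $\Hom(W,W')$ has a basis with $nn'$ elements
for each identification of a finite quotient subword of $W$ with a submodule subword of
$W'$, and $\min(n,n')$ more if $W,W'$ are bands with the same word and eigenvalue.
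\item \cite{Gr,Re} The Jordan type of $J\tp1+1\tp J'$, for Jordan blocks $J,J'$, is given
by the recursive Clebsch--Gordan rule for cyclic $2$-groups.
\item \cite{Ba,Co} The non-free indecomposable $\Lambda_1$-modules are the $\Omega^ik$ and
the $2n$-dimensional modules $V_{n,t}$, $t\in\mathbb P^1$. Modulo free summands,
$V_{n,t}\tp_1V_{n',t'}$ is zero if $t\neq t'$, and is two copies of $V_{\min(n,n'),t}$ if
$t=t'$, except that $V_{1,t}\tp_1V_{1,t}\cong V_{2,t}$ for $t\ne0,1,\infty$.
\item \cite{Au} A $\Lambda_q$-module $V$ is determined by the numbers $\dim\Hom(Q,V)$.
\end{enumerate}
\end{thm}

The method is to simplify the two factors, never their product, by a sequence of tensor
functors. The main one comes from the square-zero operator $Z^{q/2}+xX+yY$ over
$k[x,y]/(xy)$, a case of the universal nilpotent operator of Friedlander and Pevtsova
\cite{FP}. We compute it by a gluing in the spirit of Burban and Drozd \cite{BD}, breaking
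ties as Crawley-Boevey \cite{CB2} orients special letters. Complexes over $k[x,y]/(xy)$
have been classified in knot Floer theory \cite{DHST,Po}, and Theorem~\ref{rule} decomposes
their tensor products too. For abelian groups, the dependence of products on the coproduct
is studied in \cite{CI,Bl}.

Section~\ref{results} states the rule, with corollaries and examples.
Section~\ref{setup} treats the three elementary moves and termination, and
Section~\ref{legs} computes the fourth move. Section~\ref{additive} recovers the summands
that the moves lose, and Section~\ref{group} passes to the group coproduct.

\section{Results}\label{results}

\subsection{Diagrams and curves}
Gradings are by finitely generated abelian groups whose torsion is killed by $2$, and
$V\sh g$ is $V$ with degrees raised by $g$. A \emph{diagram} is a finite row of positions
$p$, each with a grading group $\Gamma_p$, in which neighbours are joined by an arrow
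pointing left or right. A \emph{representation} consists of $\Gamma_p$-graded spaces $E_p$
and data for the arrows, which are of two kinds.
\begin{itemize}
\item A \emph{differential arrow} $p\to p'$ has a degree $\gamma\in\Gamma_p=\Gamma_{p'}$.
Its data are a square-zero operator $d$ of degree $\gamma$ on $E_p$ and an isomorphism
$H(E_p,d)\cong E_{p'}$.
\item A \emph{filtration arrow} $p\Rightarrow p'$ comes with an isomorphism
$\Gamma_{p'}\cong\Gamma_p\times\Z$. Its data are an increasing filtration of $E_p$ by graded
subspaces and an isomorphism $\gr E_p\cong E_{p'}$.
\end{itemize}
Tensor products are formed at each position, with $d\tp1+1\tp d$ and the product
filtration. A graded $\Lambda_0$-module $W$ is the same thing as a representation
\[H(W,X)\xleftarrow{\;X\;}W\xrightarrow{\;Y\;}H(W,Y).\]
By Theorem~\ref{flags}, the indecomposable representations are \emph{curves} running back
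and forth along the row: either \emph{arcs}, which end at extreme positions, or
\emph{loops}, which carry a pair $(\lambda,n)$. A curve turns at a \emph{cap}, an edge given
by a differential. Where it crosses a filtration arrow it has an integer \emph{label}. The
degrees belong to the curve, so the word of a graded loop may be a square.

A \emph{source} is a position from which two arrows start. The summands of the restriction
of a curve to a source and its two neighbours are its \emph{pieces}. A loop confined to the
source is \emph{inner}.

\subsection{Four moves}
Fix curves $M$, $N$ and a source. A \emph{move} $\Phi$ replaces the source by new positions,
and each piece $W$ by a curve $\Phi W$ with the same ends, or by zero. We delete any
differential arrow that is zero on both $M$ and $N$, and any newly created pair
$\Rightarrow\cdot\Leftarrow$ in (C) or (D) on which both have only the label $0$.

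\smallskip\noindent\textbf{(A)} Replace $\cdot\Leftarrow\cdot\Rightarrow\cdot$ by
$\cdot\Rightarrow\cdot\Leftarrow\cdot$. Each piece keeps its two labels, in the opposite order.

\smallskip\noindent\textbf{(B)} Replace $\cdot\xleftarrow{d}\cdot\Rightarrow\cdot$ by
$\cdot\Rightarrow\cdots\xleftarrow{d_{-1}}\cdot\xleftarrow{d_0}\cdot\xleftarrow{d_1}\cdots$,
and symmetrically. A cap from label $n$ to label $n+j$ becomes a cap $d_j$. A piece that
crosses keeps its label.

\smallskip
Otherwise both arrows are differentials, $X$ to the left and $Y$ to the right, and the
pieces are graded strings and bands. Suppose that $Z$ is nilpotent on them, and let $q$ be
the least power of two with $Z^q=0$. Put $\bar X=(YX)^{q-1}Y$. The strings
$\bar X(X\inv\bar X)^{n-1}$, the bands whose word is a power of $\bar XX\inv$, and their
analogues with $X$ and $Y$ interchanged, are called \emph{peripheral}. The other non-free
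bands are \emph{nodal}. The next two moves send free modules and peripheral bands to zero.

\smallskip\noindent\textbf{(C)} If $q=1$, the new diagram is
\[H(W,X)\xrightarrow{d_1}\cdot\xrightarrow{d_2}\cdots\Rightarrow\cdot\Leftarrow
\cdots\xleftarrow{d'_2}\cdot\xleftarrow{d'_1}H(W,Y).\]
The pieces $Y(X\inv Y)^{n-1}$ and $X(Y\inv X)^{n-1}$ become caps $d_n$ and $d_n'$. The pieces
$(Y\inv X)^n=\Omega^nk$ and $(YX\inv)^n=\Omega^{-n}k$ cross the diagram, with labels $n$ and
$-n$ respectively.

\smallskip\noindent\textbf{(D)} If $q\ge2$, put $\zeta=Z^{q/2}$ and apply (C) to both sources of
\begin{equation}\label{double}
H(W,X)\xleftarrow{X}W\xrightarrow{\zeta}H(W,\zeta)\xleftarrow{\zeta}W\xrightarrow{Y}H(W,Y).
\end{equation}
The \emph{middle part} of the result, between the two pairs of filtration arrows, is written
\[\cdots\xleftarrow{x^2}\cdot\xleftarrow{x}H(W,\zeta)\xrightarrow{y}\cdot\xrightarrow{y^2}\cdots.\]
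A curve in it is a reduced word in $x,y$, whose syllables are its caps. We now describe
this move on words.

If $uu'$ is a direct alternating word of length $2q$, the legs $u$ and $u'^{-1}$ are
\emph{complements} of each other. The word of $\Omega\inv W$ is obtained by complementing
every leg, adding a leg of length $2q-1$ at each end that lay in the socle, and deleting one
letter at any other end; a band keeps $(\lambda,n)$. Put
$\Sigma W=\Omega W\sh{-\deg\zeta}$.

The \emph{angle} of a leg of length $\ell$ is $\ell$ when the leg is entered at its bottom,
and $2q-\ell$ when it is entered at its top. Beyond an end all angles are $0$. Let $w$ be the
word of a nodal band, or of a string with both ends in the socle. Write it in the letters
$x,y$, and form a word $v$ as follows.
\begin{itemize}
\item Replace each leg of length greater than $q$ by its complement.
\item For each leg of length $q$, read the sequences of angles outwards from its two joints.
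Take the leg or its complement, so that the bottom is at the lexicographically larger
sequence. If the sequences are equal, call the leg \emph{central} and take it direct.
\end{itemize}
Then $\Phi W$ is given by the following list.
\begin{enumerate}
\item[(D1)] The string $\bar X(X\inv\bar X)^{n-1}$ becomes the cap $d_{2n}$ on the far left,
and symmetrically.
\item[(D2)] Let $W$ be a string with both ends in the socle. Read from an $X$-end, $v$
starts with a maximal power $x^{-n}$, $n\ge0$. Delete it, and let that end leave to the left
with label $-n$. Treat $Y$-ends symmetrically. For any other non-peripheral string, apply
this to $\Omega^{-r}W$ with $r$ large, and add $r$ to both labels.
\item[(D3)] A nodal band $M(w,\lambda,n)$ without central legs becomes the loop
$(v,\lambda,n)$. If $v=v_0^2$ as a graded curve, this means $(v_0,\sqrt\lambda,2n)$.
\item[(D4)] Any other nodal band has two central legs. Write it as $M(w,\lambda,n)$ with $w$
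starting with a direct central leg $s$, so that $v=sps'p\inv$. If $\lambda\ne1$, it becomes
$(v,\lambda/(1+\lambda)^2,n)$. If $\lambda=1$, it becomes $(v',1,1)$, where $v'$ is $v^n$ with
the last $n$ of its $2n$ central legs complemented.
\end{enumerate}
For the degrees, give a joint the degree of the corresponding basis vector of $W$, increased
by $\deg\zeta$ at a peak. A basis vector of $\Phi W$ on a leg of $v$ has the degree of the
bottom of that leg, minus the degrees of the letters $X,Y$ in between. The move is undone by
complementing legs of $v$ until their directions alternate. For a loop there are two ways to
do so, which give $W$ and $\Sigma W$.

To separate these two, let $W\not\cong\Sigma W$ be a nodal band, or a string with both ends in
the socle. Let $W^\sharp$ be the middle part of $\Phi W$ with an extra $\Z/2$-grading: a basis
vector is even or odd according as the bottom of its leg in $v$ is a valley or a peak of $w$.
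The arrows $x^n,y^n$ then have parity $n-1$. For other non-peripheral strings put
$W^\sharp=(\Sigma^{-2r}W)^\sharp$, with $r$ large. Put $c(W)=\lambda/(1+\lambda)$ in case (D4),
and $c(W)=0$ otherwise.

Finally, define a graded $k[\mu^{\pm1}]$-module $T(W)$, where $\deg\mu=\deg X-\deg\bar X$. For a
band on a power of $\bar XX\inv$, it is the socle, with $\mu\inv$ acting as $\bar XX\inv$. For a
non-peripheral string it is free on the $X$-ends. Otherwise it is zero.

\subsection{The rule}

\begin{thm}\label{rule}
Let $M$ and $N$ be curves in a diagram. The following rules decompose $M\tp N$, and the
recursion terminates whichever sources are chosen.
\begin{enumerate}
\item \emph{No source.} All arrows point towards one position $o$. Let $p(M)$ be the position
of the only cap of $M$, or $o$ if there is none. If $N$ visits $p(M)$, then
$M\tp N\cong\bigoplus M\sh g$, where $g$ runs over the degrees of the basis of $N$ at $p(M)$;
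and symmetrically. If neither case applies, $M\tp N=0$.
\item \emph{Summands that are not inner.} If a move applies, it maps these summands of $M\tp N$
bijectively to the summands of $\Phi M\tp\Phi N$ that are not confined to the new positions.
Each of the latter has a unique preimage.
\item \emph{Inner summands.} These occur only in \textup{(C)} and \textup{(D)}. They are the
band summands of $W\tp W'$, where $W$ and $W'$ run over the pieces of $M$ and $N$.
\begin{enumerate}
\item The summands on a power of $\bar XX\inv$ correspond under $T$ to the torsion summands of
\[\bigl(T(W)\tp_{k[\mu^{\pm1}]}T(W')\bigr)\oplus
\Tor_1^{k[\mu^{\pm1}]}\bigl(T(W),T(W')\bigr)\sh{-\deg X}.\]
For $q\ge2$, the other peripheral bands are found by interchanging $X$ and $Y$.
\item Let $L$ be nodal. The number of summands isomorphic to $L$ or $\Sigma L$ is the
multiplicity of $\Phi L$ in $\Phi W\tp\Phi W'$. Suppose that it is non-zero and that
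$L\not\cong\Sigma L$. If $W\not\cong\Sigma W$, $W'\not\cong\Sigma W'$ and
$c=c(W)+c(W')+c(L)$ lies in $\{0,1\}$, then $L$ occurs as often as $L^\sharp$, with parity
shifted by $c$, occurs in $W^\sharp\tp W'^\sharp$. Otherwise $L$ and $\Sigma L$ occur equally often.
\item The number of free summands with socle in degree $g$ is $\dim\Hom(W^*,W')_g$, given by
Theorem~\ref{known}:1, minus the dimension in degree $g$ of the socles of the other summands.
\end{enumerate}
\item \emph{$Z$ not nilpotent at the source.} Then one curve, say $M$, is an inner loop on a power
of $XY$. Write $M=I(S)$, where $S$ is the $k[Z]$-module $YM$. Then $M\tp N$ is the sum of the
$M\tp W$ over the pieces $W$ of $N$. If $Z$ is nilpotent on $W$, then $M\tp W\cong I(S\tp W)$.
If $W=I(S')$, each indecomposable summand $U$ of $(S\tp S')\sh{\deg X}$ contributes
$I(U)\oplus I(U\sh{\deg Y})$ if $Z$ is invertible on it, and $\Lambda_0/(Z^r)\sh g$ if
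$U=k[Z]/(Z^r)\sh g$. These products of $k[Z]$-modules are given by Theorem~\ref{known}:1--2.
\end{enumerate}
\end{thm}

Call a $kD_8$-module \emph{exceptional} if it is a band $M(w,\lambda,1)$, other than
$M(XY\inv,1,1)$, where up to interchanging $X$ and $Y$
\[w=YXYX\inv\qquad\text{or}\qquad w=X(Y\inv X\inv Y\inv X)^jY\inv,\quad j\ge0.\]

\begin{thm}\label{main}
Let $M$ and $N$ be indecomposable $kD_8$-modules.
\begin{enumerate}
\item If $M=\Omega^iL$ and $N=\Omega^jL$ with $L=M(w,\lambda,1)$ exceptional, then $M\tp_1N$ is
the sum of $\Omega^{i+j}M(w,\lambda,2)$ and a free module.
\item In all other cases $M\tp_1N\cong M\tp N$, which is decomposed by Theorem~\ref{rule}.
\end{enumerate}
\end{thm}

\begin{cor}
Every band summand of the tensor product of two string modules of $D_8$ has eigenvalue $1$.
\end{cor}

\begin{proof}
We prove this for any two arcs, by induction along the recursion. The pieces are arcs, so no
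peripheral bands occur and rule 4 is never used. Free summands have eigenvalue $1$. A loop
whose image has eigenvalue $1$ has eigenvalue $1$ itself, unless it falls under (D4) with
$\lambda\ne1$. In that case its image $sps'p\inv$ has non-zero exponent sum. This is impossible,
because the arcs $\Phi M$, $\Phi N$, and hence the summands of their product, can be graded by
exponent sum.
\end{proof}

\begin{cor}\label{algebraic}
Let $M$ be an indecomposable $kD_8$-module. Apply moves to $M$ until it is zero, or has no
source, or is a loop $I(S)$. Then $M$ is algebraic if and only if no non-zero label occurs.
\end{cor}

The labels of the first move form the signature of \cite{Ar,Cr}, whose vanishing is used there
as a necessary condition.

\begin{proof}
By Theorem~\ref{main} we may use the additive product, since Heller shifts of exceptional
modules are algebraic for both. The moves are additive tensor functors
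(Sections~\ref{setup} and~\ref{legs}). A label $n\ne0$ gives the label $jn$ in the $j$th power,
so infinitely many indecomposables occur.

If all labels vanish, so do all degrees. The final curve is then algebraic by rules 1 and 4.
Moreover, $M$ is algebraic whenever $\Phi M$ is. Indeed, each curve has at most two preimages,
and peripheral bands occur in the powers of $M$ only if $M$ is one, in which case $M\tp M$ is
$M\oplus M$ plus a free module.
\end{proof}

\begin{cor}
The $kD_8$-modules
\[N=M(YX\inv Y\inv X\inv Y),\qquad L=M(XY\inv XY\inv XYX\inv Y\inv,1,1),\]
of dimensions $6$ and $8$, are faithful and not induced from proper subgroups. The first is
algebraic but not periodic. The second is periodic but not algebraic.
\end{cor}

\begin{proof}
For $\Omega\inv N$ we get $v=x\inv y^3x$, so $\Phi N$ is the single cap $y^3$ with labels $0,0$.
Hence $N$ is algebraic. It is not periodic, since $\Omega$ changes the labels. The band $L$ is
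periodic, and $\Phi L$ is the loop $x^2y\inv xy^{-2}x\inv y$. Its pieces at $H(L,\zeta)$ are two
copies of $y\inv x$, which (C) labels by $1$. So $L$ is not algebraic.

The centre acts non-trivially on both modules. Their Tate cohomology with respect to the centre,
$H(-,\zeta)$, consists of odd-dimensional modules of the quotient group. For a module induced
from a maximal subgroup, it would have only even-dimensional summands.
\end{proof}

\begin{ex}
Let $M=M(YX\inv)$, and let $N$ be as above. Move (D) gives $yx\inv$ and $y^3$, and (C) turns the
first into a crossing with label $-1$. By (B) and rule 1, the product is a cap $y^3$ with labels
$-1,-1$. Undoing (C) gives $yx\inv y^3xy\inv$, with legs $y,x\inv,y,y,yx,y\inv$. Complementing the
fourth leg undoes (D), so
\[M\tp_1N\cong M(YX\inv YX\inv Y\inv X\inv YXY\inv)\oplus kD_8.\]
\end{ex}

\begin{ex}
For $\lambda\ne0,1$, write $B(c)=M(XYX\inv Y\inv,\lambda,1)$ with $c=\lambda/(1+\lambda)$. By (D4),
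its image is the loop $x^2y^2$ with eigenvalue $c^2+c$. Let
$Q=M(XY\inv X\inv YX\inv YXY\inv,1,1)$, whose image is $x^2y^2x^{-2}y^{-2}$. Rules 4 and 3 give
\[B(c)\tp_1B(c')\cong\begin{cases}
\Omega Q&\text{if }c'=c,\\
Q\oplus kD_8&\text{if }c'=c+1,\\
B(c+c')\oplus B(c+c'+1)\oplus kD_8&\text{otherwise.}\end{cases}\]
The Loewy lengths $4,5,5$ agree with \cite[Theorem~8:3(e)]{DG}.
\end{ex}

\section{Basic setup}\label{setup}

Let $R=k[[x,y]]/(xy)$; in graded situations, completions are taken degreewise. A
\emph{complex} over $k[[t]]$ or $R$ will mean a finitely generated free module with a square-zero
endomorphism $d$. It is the sum of a contractible complex and a \emph{minimal} one, in which $d$
vanishes modulo the maximal ideal. Over $k[[t]]$ it is a sum of copies of $k[[t]]$ and of pairs
$e\mapsto t^ne'$. Such a pair is a cap of the $n$th Bockstein differential of the reduction.

\begin{lma}\label{bock}
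For complexes over $k[[t]]$, or minimal complexes over $R$, a map between the reductions lifts to
a chain map if it commutes successively with all Bockstein differentials. Hence the Bocksteins in
$x$ and $y$ give a bijection between homotopy classes of complexes over $R$ and isomorphism classes
of representations of the middle part. It respects sums and tensor products.
\end{lma}

\begin{proof}
Over $k[[t]]$, lifting is checked on the summands just listed. Over $R$, the lifts to $k[[x]]$ and
$k[[y]]$ have the same reduction, so they glue. Bockstein differentials obey the Leibniz rule.
\end{proof}

For use in Section~\ref{group}, call a differential arrow of degree zero \emph{twisted} if it acts
on products by $d\tp1+1\tp d+d\tp d$. The K\"unneth map $[a]\tp[b]\mapsto[a\tp b]$ is still an
isomorphism.

\begin{lma}\label{AB}
Moves \textup{(A)} and \textup{(B)} are tensor functors. Move \textup{(A)} is full, and so is
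\textup{(B)} on objects with $H(E,d)=0$. If $d$ is twisted and preserves the filtration, then
\textup{(B)} is a tensor functor with only $d_0$ twisted.
\end{lma}

\begin{proof}
In (A), the new space is the bigraded space of the two filtrations. The assertions are clear in a
basis compatible with both.

In (B), choose $J$ with $dF_n\subset F_{n+J}$ for all $n$, and consider the Rees complex
$(\bigoplus F_nt^n,\,t^Jd)$. Its reduction is $\gr E$, its $(J-j)$th Bockstein is $d_j$, and its last
page is $\gr H(E,d)$. Now apply Lemma~\ref{bock}. In the twisted case take $J=0$. On the $r$th page,
the term $d\tp d$ is divisible by $t^{2r}$, so it contributes only for $r=0$.
\end{proof}

\begin{lma}\label{C}
Move \textup{(C)} is a tensor functor on graded $\Lambda_1$-modules. This remains true if $X$ or $Y$
is twisted, provided that $d_1'$, respectively $d_1$, is twisted.
\end{lma}

\begin{proof}
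Place $W$ in every bidegree $(i,j)$ of a double complex with differentials $X$ and $Y$. One spectral
sequence starts with $H(W,X)$ and has the differentials $d_n=Y(X\inv Y)^{n-1}$. Let
$\kappa_X,\kappa_Y\in\{0,1\}$ record the twists. For $a$ in bidegree $(i,j)$, put
\[a\cup b=a\tp(1+\kappa_XX)^i(1+\kappa_YY)^jb.\]
Both $X$ and $Y$ are derivations of this product, hence so is each $d_n$. From the second page on,
$a\cup b=a\tp b$; and $d_1$ is just the action of $Y$. The other spectral sequence gives the $d'_n$.

Only the summands $\Omega^nk$ survive to the two last pages. The homology sheaf of the pencil $X+tY$
on $\mathbb P^1$, taken modulo torsion, is a vector bundle $\mathcal V(W)$, with
$\mathcal V(\Omega^nk)=\mathcal O(-n)$. The last pages are its fibres at $0$ and $\infty$. The
Harder--Narasimhan filtration filters both fibres, and the $\mathbb F_2$-rational generators of the
fibres of $\mathcal O(-n)$ identify the factors. This is functorial. It respects products because
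$\Omega^nk\tp\Omega^{n'}k$ is, over $\mathbb F_2$, the sum of $\Omega^{n+n'}k$ and a free module. The
values on pieces are immediate.
\end{proof}

Since $\zeta$ acts on products as $\zeta\tp1+1\tp\zeta$, move (D), as defined by \eqref{double}, is
also a tensor functor.

\begin{prop}\label{D}
The functor \textup{(D)} takes the values \textup{(D1)--(D4)}, by isomorphisms preserving the ends. It
is injective on strings with a chosen end. Its fibres on nodal bands are the sets $\{W,\Sigma W\}$.
\end{prop}

We prove this in Section~\ref{legs}, and assume it for the moment.

\begin{proof}[Proof of Theorem~\ref{rule}:1--2 and of termination]
If there is no source, a representation is determined by the graded dimensions of $E_o$ and of the
images of its differentials. So rule 1 follows from the K\"unneth formula.

A move leaves the neighbours of the source unchanged, compatibly with products. It therefore extends
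to a tensor functor on the whole diagram, which acts on curves by substituting pieces. On arcs with a
chosen end this substitution is injective. So it takes curves that are not inner injectively to curves,
and creates no symmetry of a loop. An inner loop goes to zero or to a loop in the new positions. This
proves rule 2.

Let the \emph{size} be the total rank of the differentials on $M\oplus N$. Move (D) lowers it, since
$\dim H(W,\zeta)<\dim W$ when $\zeta W\ne0$. The auxiliary products in rule 3 then have size at most that
of $\Phi M\oplus\Phi N$; after (C) they have no source. Move (C) lowers the size unless all pieces have
at most one letter, and then it merely swaps the two arrows.

Give a differential arrow its rank as weight, and a filtration arrow weight $1$. Sum the products of the
weights over all pairs in which a left-pointing arrow stands to the left of a right-pointing one. Moves
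(A), (B) and the swap preserve the size and lower this sum.
\end{proof}

\section{Shortening the legs}\label{legs}

This section proves Proposition~\ref{D}. Free and peripheral modules have $H(W,\zeta)=0$. In the string
of (D1), the zigzag of $\zeta$ and $X$ from the top end visits the vectors at depths $0,q,q-1,2q-1$ in each
copy of $\bar X$. This gives the cap $d_{2n}$.

Now let $W$ be a nodal band, or a string with both ends in the socle. By Lemma~\ref{bock}, the middle part
of $\Phi W$ corresponds to the complex
\[K(W)=(W\tp R,\ d=\zeta+xX+yY),\]
where $x$ and $y$ are graded so that $d$ is homogeneous.

\subsection{Gluing}\label{gluing}
Consider a leg with letters $z_1,\dots,z_\ell\in\{x,y\}$ from top to bottom, where $\ell\le q$. Let $U$ be
the complex with basis $f_0,\dots,f_{\ell-1}$, in which $df_{i-1}=z_if_i$ for $i<\ell$ and $df_{\ell-1}=0$.
It has two chain maps to $R$, the \emph{functionals}
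\[a=f_0^*\ \text{ at the top},\qquad b=z_\ell f_{\ell-1}^*\ \text{ at the bottom}.\]
Their angles are $2q-\ell$ and $\ell$. The \emph{type} of $b$ is $z_\ell$, and the type of $a$ is the letter
other than $z_1$. Complementing a leg preserves the angle and type at each joint. The two functionals at a
joint have different types.

Let $E$ have the joints as a basis (each standing for $k^n$ in a band). Let $C(v)$ be the cone of the map
$g\colon\bigoplus U\to E\tp R$ that attaches each functional of each leg of $v$ to its joint. Cancel each
joint that is a top against one generator $f_0$. What remains is the minimal complex whose caps are the
syllables of $v$, the extreme powers being deleted as in (D2). In its homology,
\begin{equation}\label{joints}
\text{a joint lying $j$ letters above the lower end $u$ of a syllable $z^{\pm n}$ has class $z^ju$.}
\end{equation}
In particular, $E$ embeds in $H(C(v))$.

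The complex $K(W)$ has a similar description. For a leg of $w$ with basis $e_0,\dots,e_\ell$ from top to
bottom, take $K$ of its quotient by $e_\ell$, with the functionals $e_0^*$ at the peak and $e_\ell^*d$ at the
valley. Then $K(W)$ is a subcomplex of the resulting cone, with contractible quotient. There are three cases.

If $\ell<q$, we obtain $U$ with the functionals $a$ and $b$.

If $\ell=q$, we obtain $U$ with the functionals $a$ and $a+b$.

If $\ell>q$, the vectors $e_{\ell-q},\dots,e_{q-2},\,e_{q-1}+z_qe_0$ span a subcomplex, because $z_qz_1=0$. It
is the complex $U$ of the complementary leg. Modulo $(x,y)$ these vectors are a basis of the homology, so the
inclusion is a homotopy equivalence. The functional $e_0^*$ restricts to $b$, and
$e_\ell^*d=e_{\ell-q}^*+z_\ell e_{\ell-1}^*$ restricts to $a$.

It remains to remove the extra terms on the legs of length $q$. A cone of this kind defines a
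\emph{flag system}. The space $E$ has a flag for each type, in which the vectors attached to functionals of
angle $\ge\theta$ span a subspace; an end with no functional of that type has angle $0$. Legs of length less
than $q$ give isomorphisms between factors. Each factor of angle $q$ carries an exact square-zero operator
$\epsilon$, which sends the vector attached to $b$ to the vector attached to $a$.

\begin{lma}\label{cones}
An isomorphism $f$ of flag systems extends to an isomorphism of cones.
\end{lma}

\begin{proof}
Let $\alpha$, $\alpha'$ be functionals of the same type on $U$, $U'$. Suppose that $\alpha$ has the smaller
angle, or that $\alpha=b$ and $\alpha'=a'$. We claim that there is a non-isomorphism $\phi\colon U\to U'$ with
$\alpha'\phi=\alpha$, whose composite with the other functional of $U'$ is null-homotopic. For two tops take
the projection; here $b'\phi=f_{\ell'}^*d$. For two bottoms take the inclusion. For $b$ and $a'$ take
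$\phi=f_0'\,b$.

Write $f$ as a matrix on the attached vectors of each type. Its entries either belong to such pairs, or occur
identically at both ends of two equal legs. So a combination $\phi$ of identity maps and the maps above
satisfies $g'\phi\simeq fg$. It is invertible modulo the radical, hence invertible.
\end{proof}

\subsection{Orientation}
In the flag system $\F$ of $K(W)$, the operator $\epsilon$ sends both joints of a leg of length $q$ to their
sum. Define $\F'$ in the same way, except that on each non-central leg $\epsilon$ sends the bottom in $v$ to the
top, and the top to zero.

For $r\ge0$, define a refinement $\F_r$ of $\F=\F_0$. Group the joints by the first $r$ angles seen on their
sides of type $x$ and $y$. Each group spans a space, with two flags given by the $(r+1)$st angles. A factor is
matched, along the adjacent legs, with the factor at their other ends. The exception is formed by legs of length
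$q$ whose two outward sequences agree to $r$ terms: both joints then lie in one factor, which carries $\epsilon$.
Define $\F'_r$ likewise. For large $r$ we have $\F_r=\F_r'$.

\begin{lma}\label{orient}
There is an isomorphism $\F'\to\F$ which induces, on successive associated graded spaces, isomorphisms
$\F'_r\to\F_r$ that are the identity for large $r$.
\end{lma}

\begin{proof}
Apply (A) to each space of $\F_r$. This leaves a flag on each factor. Then apply (A) to each matched pair of
factors, and (B) to each factor carrying $\epsilon$. We claim that the result is $\F_{r+1}$, and that $\F'_r$
gives $\F'_{r+1}$. Only the last step needs comment.

If the $(r+1)$st outward angles of a leg agree, the leg contributes its operator $\epsilon$ to $d_0$. Otherwise
its bottom $u$ has a larger angle than its top $t$. In $\F'_r$ we have $\epsilon u=t$. In $\F_r$ we have
$\epsilon u=t+u$, and $t+u$ has the same class as $t$ in the associated graded space. So in both systems (B)
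matches $u$ with $t$. The successive kernels and images of the $d_j$ order the joints in each graded piece by the
angle at the opposite joint, and this is the flag of $\F_{r+1}$. The claim follows.

By Lemma~\ref{AB} these functors are full, so the identity lifts from large $r$ down to $r=0$.
\end{proof}

Thus $K(W)\simeq C(v)$ if there are no central legs.

\subsection{Bands}\label{bands}
Consider the symmetries of the cyclic sequence of angles, types and degrees. One that preserves the valleys is a
symmetry of the graded word $w$, hence trivial. So there is at most one non-trivial symmetry, and it interchanges
peaks and valleys. It is either a half turn, in which case $v=v_0^2$, or a reflection through two central legs.
Lemmas~\ref{cones} and~\ref{orient} now give (D3), since a square root of a Jordan block of size $n$, on the
doubled space, is a block of size $2n$.

In the case of a reflection, fold $\F'$ along $p$. It becomes a space $V=k^n\oplus k^n$, given by the valley and
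the peak of $s$, with operators $\epsilon,\epsilon'$ from $s,s'$. If $\varphi$ is the monodromy, then
\[(1+\epsilon)(u,u')=(u',u),\qquad(1+\epsilon')(u,u')=(\varphi\inv u',\varphi u),\qquad
\epsilon\epsilon'+\epsilon'\epsilon=\varphi+\varphi\inv.\]
If $\lambda\ne1$, then $V=\im\epsilon\oplus\im\epsilon'$. A direct leg acts as the inverse of $\epsilon$, so the
monodromy along $v$ is $(\varphi+\varphi\inv)\inv$. This is a single block with eigenvalue $\lambda/(1+\lambda)^2$.

If $\lambda=1$, then $V$ is a cyclic module of a dihedral $2$-group. It is free over both $\epsilon$ and
$\epsilon'$, unchanged when they are swapped, and defined over $\mathbb F_2$. Hence it is the band with two legs
of length $n$ and eigenvalue $1$. Unfolding gives (D4).

In every case the image determines the cyclic sequence, and hence $w$ up to interchanging peaks and valleys. It then
determines $(\lambda,n)$, except that in (D4) it does not distinguish $\lambda$ from $\lambda\inv$. There the
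reflection identifies $M(w,\lambda\inv,n)$ with $\Sigma M(w,\lambda,n)$. So the fibres are as claimed. Also,
$W\cong\Sigma W$ exactly for a half turn, and for a reflection with $\lambda=1$.

\subsection{Strings}\label{strings}
A string with both ends in the socle has an even number of legs, so none is central. We may grade it by $\Z^2$,
with $\deg X$ and $\deg Y$ independent. Then $R$ is the polynomial ring modulo $xy$, and all our isomorphisms are
homogeneous and defined over $\mathbb F_2$. Two $X$-ends have different degrees.

The $X$-ends $e_i$ lie in the socle. So the arrows $d_n$ on the far left vanish, and the $e_i$ are sections of the
bundle $\mathcal V$ of the pencil $\zeta+xX$ which form a basis at $x=\infty$. Over the affine line, $\mathcal V$
is $H(C(v)/y)$ modulo torsion. This is free on the ends $u_i$ that remain when the powers $x^{-n_i}$ are deleted.

The isomorphism of Lemma~\ref{orient} fixes each joint $e_i$ modulo the joints that are not $X$-ends. By
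\eqref{joints}, therefore,
\[e_i=x^{n_i}u_i+\sum\nolimits_jP_{ij}(x)u_j,\qquad\deg P_{ij}<n_j.\]
So the $x^{n_i}u_i$ are a local basis at $\infty$, with values $e_i$. Hence
$\mathcal V=\bigoplus\mathcal O(n_i)$, and the $i$th summand joins $u_i$ to $e_i$ with label $-n_i$.

Now let $W$ be any string. Under $\Omega\inv$, an end in the socle stays there. Any other end moves to the socle,
unless its leg has length $2q-1$, in which case that leg disappears. This can go on for ever only if the lengths
of the legs are $2q-1,1,\dots,1,2q-1$, that is, if $W$ is peripheral. Otherwise we use that $W$ is
$\Omega^rk\tp\Omega^{-r}W$ up to free summands, and that $\Phi(\Omega^rk)$ crosses with labels $r,r$. Homogeneity
matches the ends. This proves (D2).

After lowering the labels by a large $r$, the image determines $v$, and $v$ determines the word of
$\Omega^{-r}W$, whose ends are valleys. This completes the proof of Proposition~\ref{D}.

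\section{Solution to the additive case}\label{additive}

It remains to prove rules 3 and 4. Rule 3(c) holds because $\Lambda_q$ has a simple socle, and the socle of
$W\tp W'$ is $\Hom(W^*,W')$.

\subsection{Peripheral bands}\label{periph}
On a non-free piece we have $X\bar X=\bar XX=0$, so the edges $X$ and $\bar X$ divide the basis into zigzags. A
closed zigzag, or one that begins and ends with $\bar X$, forces $W$ to be peripheral. A zigzag that begins and
ends with $X$ is exact for $D=X+\mu\bar X$, for every $\mu\in k$. In a non-peripheral string, the remaining
zigzags correspond to the $X$-ends. Each has one-dimensional homology for every $\mu\in k$, spanned by that end if
it lies in the socle. Consequently
\[T(W)=H(W\tp k[\mu^{\pm1}],D).\]

On $W\tp W'$, put $\omega=\sum_{i+j=q-2}Z^iY\tp Z^jY$. Since $\bar X=Z^{q-1}Y$, this element acts on the product as
$\bar X\tp1+1\tp\bar X+[X,\omega]$. Any product of $\omega$ with $\omega$, $[X,\omega]$, $\bar X\tp1$ or
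$1\tp\bar X$ vanishes. So conjugation by $1+\mu\omega$ carries $D\tp1+1\tp D$ to $D$. Rule 3(a) is now the
K\"unneth formula over $k[\mu^{\pm1}]$.

\subsection{Nodal bands}
The first assertion of 3(b) follows from Proposition~\ref{D}. If $W\cong\Sigma W$ or $W'\cong\Sigma W'$, then the
non-free part of $W\tp W'$ is $\Sigma$-invariant, and the multiplicities are equal. So assume otherwise. Since
$\Sigma^2$ fixes bands, we may also assume that strings have both ends in the socle.

Put $m=q/2$ and $\nabla=x\partial_x+y\partial_y$. For a $\Lambda_q$-module $V$, let $\tilde d=\zeta+xX+yY$ act on
$V\tp k[[x,y]]$, so that $\tilde d^2=xyZ$. For a cycle $\xi$ of $K(V)$ with a lift $\tilde\xi$, let $t(\xi)$ be the
image of $\tilde d\tilde\xi/xy$ in $K(V)$. It is well defined up to boundaries, and $d\,t(\xi)=Z\xi$. Put
\[\partial\xi=\nabla\xi+Z^{m-1}t(\xi).\]
From $[\nabla,d]=d+\zeta$ we see that $\partial\xi$ is a cycle, and that $\partial(du)=d(\nabla u+u)$. So $\partial$
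is a natural operator on $H(K(V))$. It kills the class of $1\in K(k)$, and fixes the class of
$d1\in K(\rad\Lambda_q)=K(\Omega k)$.

\begin{lma}\label{span}
If $H(V,X)=H(V,Y)=0$, then $H(K(V))$ is spanned by the images of these two classes under module maps $k\to V$ and
$\Omega k\to V$.
\end{lma}

\begin{proof}
Since completion is flat, it suffices to treat polynomial cycles. The coefficient of the highest positive power of
$x$ in a cycle lies in $\ker X=\im X$, and likewise for $y$. Subtracting boundaries, we reach $\xi=u+yYu'$. The cycle
condition gives $Xu=\zeta u=0$ and $Yu=\zeta Yu'$, so
\[0=(XY)^mu=(XY)^qu'.\]
Hence there is a map $\rad\Lambda_q\to V$ with $X\mapsto0$ and $Y\mapsto Yu'$. The image of $d1$ differs from $\xi$
by a constant cycle, that is, by an element of the socle.
\end{proof}

\begin{lma}\label{beta}
Suppose that $K(V)$ has a $\Z/2$-grading in which $x$, $y$ and $d$ are odd, and let $\pi$ be the projection onto the
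odd part. Then there is an even chain endomorphism $\beta_V$ such that, on homology,
\[\partial=\pi+\beta_V+h\qquad\text{with $h$ odd.}\]
For the product grading, $\beta_{V\tp V'}$ is homotopic to $\beta_V\tp1+1\tp\beta_{V'}$.
\end{lma}

\begin{proof}
Lift the grading to $V\tp k[[x,y]]$, and write $\tilde d=d'+xy\eta$ with $d'$ odd and $\eta$ even. Define $Z'$ and
$t'$ from $d'$ in the way that $Z$ and $t$ arise from $\tilde d$. Modulo $xy$, the operator $Z'$ is even and commutes
with $d$, the map $t'$ is odd, and
\[Z=Z'+[d,\eta],\qquad t=t'+\eta.\]
Put $\eta_r=\sum_{i+j=r-1}Z^i\eta Z'^j$, so that $[d,\eta_r]=Z^r+Z'^r$. Modulo boundaries,
\[Z^{m-1}t(\xi)=Z^{m-1}\eta\xi+\eta_{m-1}Z'\xi+Z'^{m-1}t'(\xi)=\eta_m\xi+Z'^{m-1}t'(\xi).\]
The operator $\nabla+\pi+\eta_m$ is $R$-linear, and its commutator with $d$ is the even operator $Z'^m$. So its even
part $\beta_V$ commutes with $d$. This proves the first assertion.

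On a product, each of $\nabla+\pi$, $\eta$, $Z$ and $Z'$ is the sum of its actions on the two factors. Let
$\rho(f)=Zf+fZ'$. Then $\rho(1)=[d,\eta]$, and $\eta_m=\rho^{m-1}\eta$ because $m$ is a power of two. Thus $\eta_m$
acts on the product as
\[\sum_{i+j=m-1}\bigl(\rho^i\eta\tp\rho^j1+\rho^i1\tp\rho^j\eta\bigr)
=\eta_m\tp1+1\tp\eta_m+\Bigl[d,\sum_{i+j=m-2}\rho^i\eta\tp\rho^j\eta\Bigr].\]
Taking even parts gives the second assertion.
\end{proof}

\begin{lma}\label{eigen}
Grade the minimal part of $K(W)$ by $W^\sharp$, and its contractible part arbitrarily. Then $\beta_W-c(W)$ lies in
the radical of the local ring of homotopy classes of endomorphisms.
\end{lma}

\begin{proof}
It suffices to show that $c(W)$ is an eigenvalue of $\beta_W$ on $E\subset H(K(W))$. The class of a valley comes from
a map $k\to W$. The class of a peak $e$ is represented by the part of $de$ in one of its legs, so it comes from a map
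$\Omega k\to W$. Hence, in the basis of $\F$, the operator $\partial$ is $0$ on valleys and $1$ on peaks.

By \eqref{joints}, $\pi$ has the same description in the basis of joints of $C(v)$. This is the basis of $\F'$, up to
mixing each joint with its mirror image in case (D4). So both operators preserve all the flags used in
Lemma~\ref{orient}. As $\beta_W$ is the even part of $\partial+\pi$, its eigenvalues can be computed in
$\F_r=\F'_r$, with $r$ large.

If there are no central legs, then $\partial=\pi$ there, and the eigenvalue is $0$. In case (D4), use the space $V$ of
Section~\ref{bands}. Its even part is $\im\epsilon'=\{(u,\varphi u)\}$, and its odd part is $\im\epsilon=\{(u,u)\}$.
We have
\[\partial(u,\varphi u)=(0,\varphi u)=(u',\varphi u')+(u',u'),\qquad u'=\varphi(1+\varphi)\inv u,\]
so the eigenvalue is $\lambda/(1+\lambda)$.
\end{proof}

\begin{proof}[Proof of rule 3(b)]
Let $V=W\tp W'$ and $L\not\cong\Sigma L$. The degree zero part of $H(K(L^*\tp V))$ consists of the homotopy classes
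$K(L)\to K(V)$. Let $\mathcal H$ be its quotient by the classes that are not split injective.

By Lemma~\ref{span}, $\partial$ is idempotent here, with kernel induced by maps $L\to V$ and image induced by maps
$\Sigma L\to V$. No map between $L$ and $\Sigma L$ induces a homotopy equivalence: its composite with its shift would be
a non-nilpotent, hence invertible, endomorphism. Decomposing $V$, we see that $\partial$ descends to $\mathcal H$, and
that its eigenvalues $0$ and $1$ have the multiplicities of $L$ and $\Sigma L$ in $V$.

Now use the gradings $L^\sharp$, $W^\sharp$, $W'^\sharp$. Forgetting parity keeps a curve indecomposable, and
$L^\sharp$ is not isomorphic to its parity shift, since the loop $\Phi L$ has no symmetry. So $\pi$ descends to
$\mathcal H$. Its eigenvalues $0$ and $1$ have the multiplicities of $L^\sharp$ and its shift in $W^\sharp\tp W'^\sharp$.

By Lemmas~\ref{beta} and~\ref{eigen}, we have $\partial=\pi+\beta+h$ on $\mathcal H$, where $\beta$ has the single
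eigenvalue $c(W)+c(W')+c^*$ and $c^*$ is the contribution of $L^*$. Taking $W=L$, $W'=k$ and the class of the identity
shows that $c^*=c(L)$. The odd and even parts of the equation $\partial^2=\partial$ give
\[[\beta,h]=0,\qquad h^2=\beta^2+\beta.\]
If $c\notin\{0,1\}$, then $h$ is invertible and $h\partial h\inv=\partial+1$, so the two multiplicities are equal. If
$c\in\{0,1\}$, then $h$ is nilpotent. Filtering by the images of its powers shows that $\partial$ has the same
eigenvalues as $\pi+c$.
\end{proof}

\subsection{The non-nilpotent case}
The algebra $\Lambda_0$ is free, with basis $1,X$, over its Hopf subalgebra $B$ generated by $Y$ and $Z$. A module $V$
on which $Z$ is invertible is induced from the $B$-module $YV$, and $YV\cong V/XV$ over $k[Z]$. Thus
\[I(S)\tp W\cong\Lambda_0\tp_B(S\tp W).\]
If $Z$ is nilpotent on $W$, it is invertible on this module, which is therefore $I(S\tp W)$. If $W=I(S')$, then $W$ is
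induced over $B$ from the $k[Z]$-module $S'\sh{\deg X}$. So the product is $\Lambda_0\tp_{k[Z]}(S\tp S')\sh{\deg X}$,
which decomposes as stated.

The graded Jordan type of a nilpotent $Z$ on $W$ is read from $\ker Z^r=\Hom(\Lambda_0/(Z^r),W)$, by
Theorem~\ref{known}:1. If $\deg Z=0$, Theorem~\ref{known}:2 now gives the products of $k[Z]$-modules. Otherwise $\deg Z$
has order two and $S$ is induced from $k[Z^2]$, so we apply that theorem to $Z^2$ and induce. This completes the proof
of Theorem~\ref{rule}.

\section{The group case}\label{group}

From now on $q=2$, and the modules are ungraded. The central involution of $D_8$ is $1+\zeta_1$, where
$\zeta_1=Z\sigma\tau$. Define $\Phi_1$ by \eqref{double}, with $\zeta_1$ in place of $\zeta$. By Lemma~\ref{C}, it is a
tensor functor for $\tp_1$ once the arrows $x$, $y$ and the two outermost arrows are twisted.

For $x\in k\smallsetminus\{0\}$, the operator $\zeta_1+xX$ has the same kernel and image as
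$\sigma(\zeta_1+xX)=xX+Z+\bar X$. Conjugation by $1+x\inv Y$, which fixes the socle, acts by
\begin{equation}\label{conj}
xX+Z+\bar X\longmapsto xX+(1+x\inv)\bar X,\qquad xX+Z\longmapsto xX+x\inv\bar X.
\end{equation}

\begin{lma}\label{same}
For all $W$ we have $\Phi_1W\cong\Phi W$, once the outer arrows $d_n$ of $\Phi_1$ are renamed $d_{2n}$.
\end{lma}

\begin{proof}
On a leg $e_0,\dots,e_3$ of length three, $\zeta_1e_0=e_2+e_3$ and $\zeta_1e_1=e_3$. On shorter legs $\zeta_1=Z$. In a
peripheral string, the zigzag therefore advances by one copy of $\bar X$ at each step, which gives $d_n$.

In Section~\ref{gluing}, the only change is that a one-letter leg $z$ arising as a complement has its functional $a$
multiplied by $1+z$. Take $z=x$. Absorb this unit by rescaling the leg, its bottom joint, and the following joints and
one-letter legs down the syllable. At the last joint, the other functional has type $y$ and is not the top of a
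one-letter leg. Its product with $x$ is null-homotopic, so the process stops. Thus the two complexes over $R$ are
homotopy equivalent. The equivalence preserves the classes of the $X$-ends modulo $y$, and those of the $Y$-ends modulo
$x$.

This settles bands. Let $W$ be a string with both ends in the socle. By \eqref{conj} and Section~\ref{periph}, its
$X$-ends trivialise the bundles of both pencils away from $x=0$. So the two bundles are isomorphic, compatibly with
the equivalence at $0$. Other strings follow by applying $\Omega$.
\end{proof}

\begin{lma}\label{klein}
The product of two indecomposable $\Lambda_1$-modules is unchanged by twisting $X$, or $Y$, or both, with one exception.
The square of $M(XY\inv,\lambda,1)$ becomes $M(XY\inv,\lambda,2)$, unless both are twisted and $\lambda=1$.
\end{lma}

\begin{proof}
Allow arbitrary twisting coefficients $(\kappa_X,\kappa_Y)\in k^2$. On the square in question, $X+\lambda Y$ acts as
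$(\kappa_X\lambda^2+\kappa_Y\lambda)\,Y\tp Y$, which proves the last assertion.

For any other pair, rescaling and Theorem~\ref{known}:3 show that the product with $\kappa_X\kappa_Y\ne0$ is the additive
one. Rescaling $X$ and $Y$ by the same factor fixes every $\Lambda_1$-module, so the product at $(0,\kappa)$ does not
depend on $\kappa\ne0$. By semicontinuity, its numbers $\dim\Hom(Q,-)$ lie between the generic ones and those at $(0,0)$,
which are equal. Now apply Theorem~\ref{known}:4.
\end{proof}

\begin{prop}\label{upto}
In case 2 of Theorem~\ref{main}, the modules $M\tp_1N$ and $M\tp N$ have the same non-free summands, up to Heller shifts
of bands. In case 1, the non-free part of $M\tp_1N$ is $M(w,\lambda,2)$ or its Heller shift.
\end{prop}

\begin{proof}
We begin with the peripheral bands. Restrict $M(\bar XX\inv,\lambda,n)$ to the Klein four-group
$\langle\sigma,1+\zeta_1\rangle$. If $\varphi$ is the monodromy, then $X\inv\zeta_1$ is the companion matrix of
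$t^2+\varphi t+\varphi$. So the restriction is $V_{n,t_1}\oplus V_{n,t_2}$, where $t_1,t_2\ne0,1$ are the two distinct
roots of $t^2+\lambda t+\lambda$. By \eqref{conj} and Section~\ref{periph}, the restriction of no other indecomposable has
a summand $V_{n,t}$ with $t\ne0,1,\infty$. Hence Theorem~\ref{known}:3 determines the peripheral band summands of
$M\tp_1N$. They agree with rule 3(a), except for the square of a band with $n=1$.

The other non-free summands are determined, up to Heller shifts of bands, by $\Phi_1(M\tp_1N)$. By Lemma~\ref{same}, we
must compare the twisted and untwisted products of $\Phi M$ and $\Phi N$.

We claim that $y$ commutes successively with $x,x^2,\dots$, and preserves the filtration that follows them. Indeed, $y$ is
induced by $1+\tau$, and $\tau X\tau=X+\zeta_1+X\zeta_1$. Suppose that $\zeta_1a_0=0$ and $\zeta_1a_{i+1}=Xa_i$ for
$i<n-1$. Then the vectors $a_i'=\tau\sum_j\binom ija_j$ satisfy the same equations, and
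$Xa'_{n-1}\equiv\tau Xa_{n-1}$ modulo $\im\zeta_1$. Also, $\tau$ normalises the Klein four-group, so it permutes the
homomorphic images of each $\Omega^nk$. This proves the claim.

We can therefore move $y$ to the left by applying (C) repeatedly, and then (B), and move $x$ to the right in the same way.
By Lemmas~\ref{AB} and~\ref{C}, these moves are tensor functors for both products. Afterwards every arrow to the left of
$y$ points right, and every arrow to the right of $x$ points left. So no later move involves a twisted arrow, and rule 1
is not affected by twists.

The two products can thus differ only in the inner summands of the moves (C) just made. By Lemma~\ref{klein}, this happens
exactly when $\Phi M=\Phi N$ is a loop $x^ay\inv$ or $y^ax\inv$ with $a\ge1$ and block size $1$, other than
$(xy\inv,1,1)$. The twisted product is then the same loop with block size $2$. By (D3), such a loop is an image only for
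odd $a=2j+1$, and its preimages are the nodal exceptional bands and their Heller shifts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Consider the two algebraic families of $\Lambda_2$-modules
\[V_\kappa=M\tp_\kappa N,\qquad V'_\kappa=\Omega M\tp_\kappa N,\qquad\kappa\in k.\]
For $\kappa\ne0$, rescaling $X$ and $Y$ by $\kappa$ relates $\tp_\kappa$ to $\tp_1$. It preserves $\tp$ and the set of
exceptional modules. So Proposition~\ref{upto} holds for every $\kappa\ne0$.

In case 2, it follows that the isomorphism class of $V_\kappa\oplus V'_\kappa$ does not depend on $\kappa$. For any $Q$, the
functions $\dim\Hom(Q,V_\kappa)$ and $\dim\Hom(Q,V'_\kappa)$ are upper semicontinuous and have constant sum. Hence both are
constant, and $V_1\cong V_0$ by Theorem~\ref{known}:4.

In case 1 we may take $M=N=L$. If $L$ is peripheral, then $M(w,\lambda,2)$ is its own Heller shift, and we are done.
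Otherwise $L^\sharp$ is purely even and $c(L)=0$, so Theorem~\ref{rule} shows that $V_0$ is $L\oplus L$ plus a free module.
The socle of $V_\kappa\oplus V'_\kappa$ has constant dimension, and hence, as before, so has that of $V_\kappa$. The modules
$L\oplus L$, $M(w,\lambda,2)$ and $\Omega M(w,\lambda,2)$ have socles of equal dimension. Thus $V_1$ has as many free
summands as $V_0$, and its non-free part has dimension $2\dim L$. Since $\dim\Omega L=\dim L+4$, that part is
$M(w,\lambda,2)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ar} L.~Archer, On certain quotients of the Green rings of dihedral $2$-groups, \emph{J. Pure Appl. Algebra} 212 (2008).
\bibitem{Au} M.~Auslander, Representation theory of finite-dimensional algebras, \emph{Contemp. Math.} 13 (1982).
\bibitem{Ba} V.~A.~Ba\v{s}ev, Representations of the group $Z_2\times Z_2$ in a field of characteristic $2$, \emph{Dokl. Akad. Nauk SSSR} 141 (1961).
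\bibitem{Be} C.~Bessenrodt, Endotrivial modules and the Auslander--Reiten quiver, \emph{Progr. Math.} 95 (1991).
\bibitem{Bl} J.~Bloom, Families of Green rings for abelian restricted Lie algebras, arXiv:2506.02388.
\bibitem{Bo} V.~M.~Bondarenko, Representations of bundles of semichained sets and their applications, \emph{St. Petersburg Math. J.} 3 (1992).
\bibitem{BD} I.~Burban and Yu.~Drozd, Derived categories of nodal algebras, \emph{J. Algebra} 272 (2004).
\bibitem{CI} J.~F.~Carlson and S.~B.~Iyengar, Hopf algebra structures and tensor products for group algebras, \emph{New York J. Math.} 23 (2017).
\bibitem{Co} S.~B.~Conlon, Certain representation algebras, \emph{J. Austral. Math. Soc.} 5 (1965).
\bibitem{Cr} D.~A.~Craven, On the tensor products of modules for dihedral $2$-groups, arXiv:0801.2723.
\bibitem{CB1} W.~W.~Crawley-Boevey, Maps between representations of zero-relation algebras, \emph{J. Algebra} 126 (1989).
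\bibitem{CB2} W.~W.~Crawley-Boevey, Functorial filtrations II: clans and the Gelfand problem, \emph{J. London Math. Soc.} 40 (1989).
\bibitem{DHST} I.~Dai, J.~Hom, M.~Stoffregen and L.~Truong, More concordance homomorphisms from knot Floer homology, arXiv:1902.03333.
\bibitem{DG} E.~Darp\"o and C.~C.~Gill, The Loewy length of a tensor product of modules of a dihedral two-group, arXiv:1202.5385.
\bibitem{FP} E.~M.~Friedlander and J.~Pevtsova, Constructions for infinitesimal group schemes, \emph{Trans. Amer. Math. Soc.} 363 (2011).
\bibitem{Gr} J.~A.~Green, The modular representation algebra of a finite group, \emph{Illinois J. Math.} 6 (1962).
\bibitem{Kr} H.~Krause, Maps between tree and band modules, \emph{J. Algebra} 137 (1991).
\bibitem{Po} D.~Popovi\'c, Link Floer homology splits into snake complexes and local systems, arXiv:2306.05546.
\bibitem{Re} J.-C.~Renaud, The decomposition of products in the modular representation ring of a cyclic group of prime power order, \emph{J. Algebra} 58 (1979).
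\bibitem{Ri} C.~M.~Ringel, The indecomposable representations of the dihedral $2$-groups, \emph{Math. Ann.} 214 (1975).
\end{thebibliography}

\end{document}
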